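\documentclass[a4paper]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate,1]{label=\textup{(\alph*)}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand\ve{\varepsilon}
\newcommand\bR{{\mathbb R}}
\newcommand\bT{{\mathbb T}}
\newcommand\cA{{\mathcal A}}
\newcommand\cW{{\mathcal W}}
\newcommand\bv{{\mathbf v}}
\newcommand\bE{{\mathbf E}}
\newcommand\hz{{\hat z}}
\newcommand\Const{C_\#}
\newcommand\const{c_\#}
\newcommand\vol{\operatorname{vol}}
\newcommand\dv{\operatorname{div}}
\newcommand\supp{\operatorname{supp}}

\begin{document}
\title[Central foliations are typically singular]{Nearly neutral central foliations are typically singular, unless they contract}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth partially hyperbolic diffeomorphisms and endomorphisms with a nearly neutral central direction, a class that contains the fast-slow systems. We prove that, for an open and dense set of such maps, the centre-stable foliation is absolutely continuous only where the dynamics collapses its leaves. It follows that, for an open and dense set of volume preserving (or symplectic) diffeomorphisms in this class, the central foliation is singular, whatever the dimension and the topology of its leaves. For fast-slow maps of the two-torus we decide the case of zero central exponent.
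\end{abstract}
\keywords{Partially hyperbolic, central foliation, absolute continuity, fast-slow systems}
\maketitle

\section{Introduction}
De Simoi, Liverani, Poquet and Volk \cite{DLPV} investigated the fast-slow maps
\begin{equation}\label{eq:fs}
F_\ve(x,\theta)=(f(x,\theta),\theta+\ve\omega(x,\theta)),
\end{equation}
where each $f_\theta=f(\cdot,\theta)$ is expanding. They found that the central Lyapunov exponent can be positive while the slow variable is trapped near a sink, and that the central foliation then fails to be absolutely continuous. They left open the case of zero exponent, pointing out that both behaviours occur there. Much has since been learned about the physical measures of \eqref{eq:fs}, see \cite{CL,DFF}. Here we address the question about the foliation, and the general problem to which it belongs: \emph{when is a central foliation absolutely continuous?}

Let $\cW$ be a continuous foliation with $C^1$ leaves. Disintegrate the volume along its plaques and compare each conditional measure with the volume of the leaf. There is a set $\cA(\cW)$, unique up to null sets, that carries the absolutely continuous parts, while its complement carries the singular parts. The foliation is \emph{absolutely continuous} if $\cA(\cW)$ has full volume. It is \emph{singular} if $\cA(\cW)$ is null, that is, if a set of full volume meets every leaf in a set of zero leaf volume.

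The previous results can be sorted as follows.
\begin{itemize}
\item{\bf Negative exponents:} Pesin theory gives absolute continuity of the centre-stable foliation. Viana and Yang \cite{VY} showed that this can be robust, and proved a rigidity alternative for circle leaves.
\item{\bf Compact leaves, non-zero sum of exponents:} Leaves of bounded volume cannot expand forever. This yields the examples of Shub, Ruelle and Wilkinson \cite{SW,RW}, the theorem of Hirayama and Pesin \cite{HP} and that of \cite{DLPV}. The sum can be made non-zero by $C^1$ perturbations \cite{BB}.
\item{\bf Non-compact leaves, or zero sum:} The results concern particular conservative families, mostly with one-dimensional centre \cite{SX,Go,AVW1,AVW2}, or near algebraic models \cite{DWX}.
\end{itemize}
These works support the long-standing expectation that the central foliation of a typical conservative system is not absolutely continuous. To our knowledge no criterion was available that is independent of the dimension and topology of the leaves and of the values of the exponents. Note that for symplectic maps the sum of the central exponents always vanishes.

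\subsection{The systems}
Let $F$ be a $C^\infty$ local diffeomorphism of a closed connected manifold $M$. Let $\hat M$ be the compact space of its full orbits $\hz=(z_j)_{j\in\mathbb Z}$. We assume that there are a continuous invariant splitting $T_{z_0}M=E^u(\hz)\oplus E^c(\hz)\oplus E^s(\hz)$, with $E^u,E^c\ne0$, a metric and numbers $1<\kappa<\lambda$ such that
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item\label{A1} $\|(DF|_{E^u})^{-1}\|<\lambda^{-1}$, \ $\|DF|_{E^s}\|<\lambda^{-1}$, \ $\|(DF|_{E^c})^{\pm1}\|<\kappa$;
\item\label{A2} $\kappa^N<\lambda$.
\end{enumerate}
Here $N$ is an absolute constant, fixed by the proofs. The bundle $E^{cs}=E^c\oplus E^s$ depends only on $z_0$.

These conditions are open. They hold for \eqref{eq:fs} with $\ve$ small, and near every partially hyperbolic map that is isometric on its central bundle. Examples are isometric extensions of Anosov maps, time-one maps of Anosov and frame flows, and toral automorphisms with isometric centre. All spaces of maps carry the $C^\infty$ topology.

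\subsection{Conservative systems}
A diffeomorphism is \emph{dynamically coherent} if it has invariant foliations tangent to $E^{cs}$ and to $E^c\oplus E^u$. Their intersection is the central foliation.

\begin{thm}\label{thm:cons}
Consider the diffeomorphisms that satisfy \ref{A1}, \ref{A2}, with $E^s\neq0$, and preserve a given volume form, or a given symplectic form. There is an open and dense subset in which every dynamically coherent map has singular central foliation.
\end{thm}

\subsection{General systems}
Each unstable plaque carries a canonical measure. Move the plaque in a central direction and project its measure back along $E^{cs}$. We call $F$ \emph{observable} if the result always changes to first order (Definition \ref{def:obs}). This property does not require $E^{cs}$ to be integrable.

\begin{thm}\label{thm:dense}
Observable maps are open and dense among the maps satisfying \ref{A1}, \ref{A2}. The same holds among those preserving a given volume form or symplectic form.
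\end{thm}

Call two points of a leaf \emph{asymptotic} if the distance of their forward iterates, measured along the leaves, tends to zero. The next result is a converse to Pesin's absolute continuity theorem.

\begin{thm}\label{thm:main}
Let $F$ be observable, let $\cW$ be an invariant foliation tangent to $E^{cs}$, and let $\cA=\cA(\cW)$.
\begin{enumerate}
\item\label{i:asym} For almost every $z\in\cA$, the points of the plaque of $z$ that are asymptotic to $z$ form a set of positive leaf volume.
\end{enumerate}
Moreover, for each ergodic absolutely continuous invariant probability $\mu$:
\begin{enumerate}[resume]
\item\label{i:neg} if all central exponents are negative, then $\mu(\cA)=1$;
\item\label{i:pos} if some central exponent is positive, then $\mu(\cA)=0$;
\item\label{i:zero} suppose that $E^s=0$, that the leaves are the compact fibres of a continuous fibration and that $F$ is injective on each of them; if the sum of the central exponents is non-negative, then $\mu(\cA)=0$.
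\end{enumerate}
\end{thm}
Claim \ref{i:neg} is classical and does not use observability. It is included for comparison.

\subsection{Fast-slow systems}
Consider \eqref{eq:fs} on $\bT^q\times\bT^d$, with $f$ and $\omega$ smooth. A periodic point of $f_\theta$, of period $p$, has a smooth continuation $x(\theta)$ and a multiplier $\log|\det Df_\theta^p(x(\theta))|$. Call $\theta$ \emph{detectable} if the differentials of these multipliers at $\theta$ span $\bR^d$.

\begin{thm}\label{thm:fs}
The map $F_\ve$ is observable for all small $\ve>0$ in each of the following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
\item every $\theta$ is detectable;
\item $q=d=1$, the detectable $\theta$ are dense, and for no $\theta$ is $\omega(\cdot,\theta)$ cohomologous to a constant.
\end{enumerate}
If moreover $d=1$, and $\mu$ is an ergodic absolutely continuous invariant probability with central exponent $\chi_c$, then $\mu(\cA)=1$ when $\chi_c<0$ and $\mu(\cA)=0$ when $\chi_c\ge0$.
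\end{thm}

Thus zero exponent falls on the singular side. The density condition in (ii) fails only if all multipliers are constant on some interval. It cannot be omitted, as the skew products $(f(x),\theta+\ve\omega(x))$ show. For the existence of $\mu$ see \cite{Ts,CL}.

\subsection{Strategy and limitations}
For an observable map, two unstable plaques at a small central distance $D$ carry measures that differ by at least $\const D$ in total variation. If the holonomy is absolutely continuous, then by Lebesgue differentiation this difference vanishes at small scales, hence the plaques must approach each other under iteration. This is in the spirit of Kakutani's dichotomy \cite{Kak} and of Katok's example \cite{Mi}. The word ``observable'' is borrowed from control theory.

The main difficulty is Theorem \ref{thm:dense}, since the invariant bundles are only H\"older functions of the map. We overcome it by working with integrated quantities, which have a linear response as in Dolgopyat's work \cite{Do}. We then exclude parameters by using very many independent perturbations, an idea found in \cite{Ts,LZ}.

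We do not know how to remove \ref{A2}. Also, in the setting of Theorem \ref{thm:main}\ref{i:zero}, one case with $\dim E^c\geq2$ remains undecided: largest central exponent zero and another one negative.

\tableofcontents

\section{Standard pairs: a recap}\label{sec:pairs}
The material of this section is a version of the usual graph transform \cite{HPS,Do}. We give the estimates in the form needed later. As usual, $\Const,\const$ denote positive constants that may change from line to line.

Fix a smooth bundle $E_0$ that is $C^0$-close to $E^{cs}$, and then multiply the metric by a large constant. Let $W(\hz)$ and $W^\circ(\hz)$ be the unstable plaques centred at $z_0$ of radius $1$ and $1/4$. Let $J^u$ be the unstable Jacobian. The plaque carries the measure $m$ with density
\[
\prod_{j\ge1}J^u(z_{-j})/J^u(w_{-j}),
\]
where each point is taken with its past. These measures are preserved by $F$ up to constant factors. Plaques and densities depend continuously on $(F,\hz)$, together with all their derivatives.

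Around each plaque we use the tubular coordinates $(w,y)\mapsto\exp_w(y)$, $y\in E_0(w)$, and we identify $E_0(z_0)$ with $E^c\oplus E^s$ modulo $E^u$. In local trivialisations along an orbit, $F$ and all nearby maps take the form
\begin{equation}\label{eq:local}
(w,y)\mapsto(Aw,By)+\mathcal O(\eta),\qquad B=B^c\oplus B^s,
\end{equation}
where $A,B^c,B^s$ obey the bounds in \ref{A1}. The error is measured in $C^k$ on bounded sets, and $\eta$ is as small as we wish. Here $k$ is a large absolute constant. Each operation below loses a bounded number of derivatives and is performed a bounded number of times, so we do not track the orders $l\le k-2$ of the norms.

A \emph{pair} over $W$ is $\ell=(V,Q)$, where $V$ is a section of $E_0$ over $W$ and $Q$ is a function. It represents the measure $m_\ell$ obtained by lifting $e^Qm$ to the graph of $V$. It is \emph{standard} if $V$, $dQ$ and their derivatives, up to the orders in use, are bounded by one. Its \emph{central coordinate} is
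\[
s(\ell)=(\pi^cV(z_0),Q(z_0))\in\bE(\hz):=E^c(\hz)\oplus\bR .
\]
The distance of two pairs is $D=\|V-V'\|_{C^l}+\|dQ-dQ'\|_{C^{l-2}}$.

Let $F_t$ be a smooth family with $F_0=F$. Pushing $m_\ell$ forward by $F_t$ gives a pair over the next plaque, the \emph{graph transform} of $\ell$. We write $\Xi$ for the map induced on the base.

A quantity depending on $n$ is \emph{moderate} if it is at most $\Const\kappa^{an}$, and \emph{negligible} if it is at most $\Const\kappa^{an}\lambda^{-bn}$. Here $a,b>0$ are absolute constants. Only finitely many of them occur, and $N$ is chosen last. Hence negligible quantities decay exponentially, even after multiplication by moderate ones.

\begin{lem}\label{lem:growth}
Let $\ell(p)$ be a family of pairs with bounded derivatives in $(w,p)$ and $\ell(0)=0$, and let $t$ be among the parameters $p$. For $|p|\le\const\kappa^{-2n}$, the first $n$ graph transforms of $\ell(p)$ under $F_t$ are standard. Their derivatives, and those of the maps $\Xi$, are moderate.
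\end{lem}
\begin{proof}
At step $j$ put $p=\const\kappa^{-2j}p'$. In the variables $(w,p',y)$ the dynamics is a small $C^k$ perturbation of $(Aw,\kappa^2p',By)$. Thus $p'$ is an additional expanding variable, and it dominates $B$. The graph transform therefore preserves a small ball of functions $V(w,p')$, $|p'|\le1$, that vanish at $p'=0$. The function $Q$ is transformed by $Q\mapsto(Q-\log\operatorname{Jac}_m\Xi)\circ\Xi^{-1}$, which contracts derivatives and adds a small term. Returning to $p$ gives the claim.
\end{proof}
By rescaling $p$, the lemma also applies to initial families with moderate derivatives.

\begin{lem}\label{lem:memory}
Let $\ell_j,\ell_j'$, $-n\le j\le0$, be two sequences of standard pairs along an orbit, each obtained from its predecessor by the graph transform of $F_t$. Let $D_j$ be their distances. Then
\[
D_0\le\Const\bigl(|\pi^c(V_0-V_0')(z_0)|+(\kappa^2/\lambda)^nD_{-n}\bigr).
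\]
The same holds for solutions of the linearised graph transform.
\end{lem}
\begin{proof}
Set
\begin{gather*}
c_j=|\pi^c(V_j-V_j')(z_j)|,\qquad q_j=\|dQ_j-dQ'_j\|_{C^{l-2}},\\
b_j=|\pi^s(V_j-V_j')(z_j)|+\|d(V_j-V_j')\|_{C^{l-1}}.
\end{gather*}
By \eqref{eq:local},
\begin{gather*}
c_{j+1}\ge\kappa^{-1}c_j-\Const\eta b_j,\qquad b_{j+1}\le\kappa\lambda^{-1}b_j+\Const\eta c_j,\\
q_{j+1}\le\kappa\lambda^{-1}q_j+\Const(b_j+c_j).
\end{gather*}
The cone $b\le c$ is thus invariant. Inside it $c_{j+1}\ge\kappa^{-2}c_j$, and outside it $b_{j+1}\le\kappa^2\lambda^{-1}b_j$. Hence
\[
b_{-j}+c_{-j}\le2\kappa^{2j}c_0+2(\kappa^2/\lambda)^{n-j}b_{-n}.
\]
Insert this in the recursion for $q_j$ and sum.
\end{proof}

We can now describe how plaques vary in the central direction. At time $-n$ take the pairs $V\equiv\xi\in E^c$, $Q=0$, and apply $n$ graph transforms of $F_t$. At the origin, the derivative of the map $\xi\mapsto\pi^cV(z_0)$ is $DF^n|_{E^c}$, which has a moderate inverse. We invert this map and add a constant to $Q$. The result is the \emph{central family}
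\[
\ell_n(s,t),\qquad s(\ell_n(s,t))=s .
\]
It is defined for $|s|,|t|\le\const\kappa^{-an}$ and has moderate derivatives.

Lemma \ref{lem:memory} and interpolation between $C^0$ and higher norms give:
\begin{enumerate}[label=\textup{(U)}]
\item\label{U} Let a family of pairs be parametrised by its central coordinate on a ball of radius $\const\kappa^{-an}$, and have moderate derivatives. If it comes from standard pairs through $n$ graph transforms of $F_t$, then it differs negligibly from $\ell_n$, together with its derivatives.
\end{enumerate}
In particular the Taylor coefficients of $\ell_n$ at the origin converge as $n\to\infty$, uniformly and with negligible error. For $\bv=(v,\beta)\in\bE(\hz)$ define the \emph{central variation}
\[
(V_\bv,Q_\bv)=\lim_{n\to\infty}\partial_\bv\ell_n(0,0).
\]
It is continuous in $(F,\hz,\bv)$, and $V_\bv(z_0)=v$ modulo $E^u$. By Lemma \ref{lem:memory}, it is the only solution of the linearised graph transform along the past of $\hz$ that has central coordinate $\bv$ and size $\mathcal O(\kappa^{3j})$ at time $-j$.

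\section{Visible versus invisible directions}
Let $\pi^u,\pi^{cs}$ be the projections of the splitting $E^u\oplus E^{cs}$. For $g\in C_c^\infty(W^\circ)$ put
\[
\Theta_\bv(g)=\int_W\bigl(dg(\pi^uV_\bv)+gQ_\bv\bigr)\,dm .
\]

\begin{defn}\label{def:obs}
A vector $\bv\in\bE(\hz)\setminus\{0\}$ is \emph{invisible} if $\Theta_\bv=0$. The map $F$ is \emph{observable} if it has no invisible vector.
\end{defn}

Since $\Theta_{(0,\beta)}(g)=\beta\int g\,dm$, an invisible vector has $v\ne0$. Invisibility is equivalent to
\begin{equation}\label{eq:invisible}
\int_W\bigl(d\phi(V_\bv)+\phi Q_\bv\bigr)\,dm=\int_Wd\phi(\pi^{cs}V_\bv)\,dm
\end{equation}
for all smooth $\phi$ on a neighbourhood of $W$ whose restriction to $W$ is supported in $W^\circ$. The left hand side is the derivative of $m_\ell(\phi)$ along the variation.

Property \eqref{eq:invisible} does not refer to $E_0$ and is preserved by $F$. By uniqueness, the image of a central variation is a central variation on every plaque of the image. So, if \eqref{eq:invisible} holds near $z_0$, then for large $j$ there is an invisible vector at every point of the $F^j$-image of a smaller plaque. In particular, observability does not depend on our choices.

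If $F_i\to F$, every accumulation point of invisible unit vectors of the $F_i$ is invisible for $F$, by continuity of $\Theta$. By compactness, \emph{observability is an open property}.

The next lemma turns observability into an estimate at positive distance.

\begin{lem}\label{lem:TV}
Let $F$ be observable and $\cW$ an invariant foliation tangent to $E^{cs}$. There are $c_*,r_*,n_*>0$ with the following property. Let $\ell_j,\ell'_j$ be as in Lemma \ref{lem:memory}, with $t=0$, and suppose that the graph of $\ell_j$ contains $z_j$. Assume
\[
n\ge n_*,\qquad D_0\le r_*,\qquad D_{-j}\le\kappa^{3j}D_0\quad(0\le j\le n).
\]
Let $H$ be the $\cW$-holonomy from $\ell_0'$ to $\ell_0$, and let $B$ be the part of $\ell_0$ over the plaque of radius $1/2$. Then, for all $\gamma>0$,
\[
|m_{\ell_0}-\gamma H_*m_{\ell_0'}|(B)\ge c_*D_0\,m_{\ell_0}(B).
\]
\end{lem}
\begin{proof}
Normalise $Q_0(z_0)=Q_0'(z_0)=0$. If the claim is false, there is a sequence of examples with $n\to\infty$, $0<D_0\to0$ and left hand side $o(D_0)$.

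Pass to a subsequence along which the orbits converge. By Lemma \ref{lem:memory}, each $\ell_{-j}$ tends to the unstable plaque of the limit orbit. The differences $(\ell_{-j}'-\ell_{-j})/D_0$ converge, in a norm of lower order, to a solution of the linearised equation of size $\mathcal O(\kappa^{3j})$. This is the central variation of some $(v,0)$. Since $(\kappa^5/\lambda)^n\to0$, Lemma \ref{lem:memory} also shows that $v\neq0$.

The leaves are tangent to the continuous bundle $E^{cs}$. Hence, read in the base $W$, the map $H$ moves points by $D_0\pi^uV_{(v,0)}+o(D_0)$. Therefore, for each test function $g$,
\[
\int g\circ H\,dm_{\ell_0'}-\int g\,dm_{\ell_0}=D_0\,\Theta_{(v,0)}(g)+o(D_0).
\]
Taking $g\ge0$ we find $\gamma-1=\mathcal O(D_0)$, so we may assume $(\gamma-1)/D_0\to\beta$. It follows that $\Theta_{(v,\beta)}=0$, a contradiction.
\end{proof}

\section{On the structure of the absolutely continuous part}\label{sec:ac}
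In this section we prove Theorem \ref{thm:main}\ref{i:asym}. Take a foliation box of $\cW$ with smooth coordinates $(x,y)$ in which the discs $\Delta_y=\{y=\text{const}\}$ are transverse to the plaques. Identify each $\Delta_y$ with the space $Y$ of plaques. Let $\nu_y$ be Lebesgue measure on $\Delta_y$, seen as a measure on $Y$, and let $\bar\nu$ be the projection of the volume to $Y$.

After a bounded number of iterates, the images of $(\Delta_y,\nu_y)$ are standard pairs around each of their points.\footnote{For an endomorphism, extend the past of the initial point arbitrarily.} For $w\in\Delta_y$, let $B_n(w)\subset\Delta_y$ be the preimage of the unit ball of $F^n\Delta_y$ centred at $F^nw$. By expansion and bounded distortion there is a fixed enlargement $B_n^*(w)$ of this ball with the following properties: $\nu_y(B_n^*(w))\le\Const\nu_y(B_n(w))$, and $B_n^*(w)$ contains every $B_{n'}(w')$, $n'\ge n$, that meets $B_n(w)$. Hence the Vitali covering lemma holds for these sets, and so does the Lebesgue differentiation theorem for finite measures.

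\smallskip\noindent\emph{Choice of a small ball.}
Let $E\subset\cA$ be the set of points of the box at which claim \ref{i:asym} fails, and suppose $\vol E>0$. Write $\nu_y=\nu_y^E+\nu_y^R$, where $\nu^E_y$ is the restriction to $E$. Since $E\subset\cA$, the volume on $E$ is absolutely continuous with respect to $\bar\nu\times dy$. Thus $y\mapsto\nu_y^E$ is an integrable function with values in $L^1(\bar\nu)$.

Choose $y$ with $\nu_y^E\ne0$ that is a Lebesgue point of this function, and of the functions $y\mapsto\nu^R_y(\psi)$ for a countable dense set of continuous $\psi$. For each compact $K\subset Y$, the average of $|\nu_{y'}-\nu_y|(K)$ over $|y'-y|<r$ then has upper limit at most $2\nu_y^R(K)$ as $r\to0$.

Fix a small $\tau>0$. Take a density point $w_0$ of $E$ in $\Delta_y$. For large $n_1$, the set $B=B_{n_1}(w_0)$ and the closure $K$ of its enlargement satisfy $\nu_y^R(K)\le\tau\nu_y(B)$. Hence, in every neighbourhood of $y$, there is a set of positive measure of $y'$ such that
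\begin{equation}\label{eq:close}
|\nu_{y'}-\nu_y|(K)\le3\tau\nu_y(B).
\end{equation}

\smallskip\noindent\emph{Most pairs never separate.}
Fix such a $y'$, very close to $y$. For $w\in B$ let $D_n(w)$ be the distance of the images of $(\Delta_y,\nu_y)$ and $(\Delta_{y'},\nu_{y'})$ near $F^nw$. In one step it grows at most by a constant factor $C_0$.

Suppose that $D_n(w)$ exceeds $r_*/C_0$, and let $n$ be the first time at which it does. As $y'$ is close to $y$, this time is as large as we wish. Lemma \ref{lem:TV} applies, and by invariance of $\cW$ it gives
\[
|\nu_y-\nu_{y'}|(B_n(w))\ge\const\nu_y(B_n(w)).
\]
By the covering lemma and \eqref{eq:close}, these $w$ have measure at most $\Const\tau\nu_y(B)$.

\smallskip\noindent\emph{Pairs that do not separate are asymptotic.}
Let $h$ be the density of the absolutely continuous part of $\nu_{y'}$ with respect to $\nu_y$. By \eqref{eq:close}, $h>0$ on $B$ outside a set of measure $3\tau\nu_y(B)$. At almost every $w$ with $h(w)>0$,
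\begin{equation}\label{eq:diff}
\frac{|\nu_y-h(w)^{-1}\nu_{y'}|(B_n(w))}{\nu_y(B_n(w))}\longrightarrow0 .
\end{equation}
Suppose also that $D_n(w)\le r_*/C_0$ for all $n$ and that $\limsup D_n(w)>0$. At large times $n$ for which $D_n$ is close to this upper limit we have $D_{n-j}\le\kappa^{3j}D_n$ for all $j$. Then Lemma \ref{lem:TV} contradicts \eqref{eq:diff}. Hence $D_n(w)\to0$.

\smallskip
If $\tau$ is small, we have shown that at least half of the points $w\in B$ belong to $E$ and are asymptotic to the point of their plaque lying on $\Delta_{y'}$. This holds for a set of $y'$ of positive measure. By Fubini's theorem, some $w\in E$ is asymptotic to a subset of its plaque of positive leaf volume. This contradicts the definition of $E$. \qed

\section{Observability is typical}\label{sec:dense}
We now prove the density in Theorem \ref{thm:dense}. Let $X_1,\dots,X_J$ be smooth vector fields, divergence free or Hamiltonian in the two conservative cases. Let $\varphi_t$ be the composition of their flows at times $t_1,\dots,t_J$, and put $F_t=F\circ\varphi_t$. We will choose the fields so that $F_t$ is observable for some arbitrarily small $t$.

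\subsection{Projecting at a finite time}
Fix $\hz$, put $W=W(\hz)$, and let $g\in C_c^\infty(W^\circ)$. Regard $F^jW$ as the disc $W$, with the same measure $m$ and with the pulled back metric $|\cdot|_j$. It is covered by unstable plaques, so Lemma \ref{lem:growth} applies over it. Moreover,
\begin{equation}\label{eq:g}
|d^lg|_j\le\Const\lambda^{-j}\sum_{1\le i\le l}|d^ig|_0\qquad(l\ge1).
\end{equation}

A small pair $\ell$ over $W$ evolves under $F_t$ into pairs $(V_j,Q_j)$ over $F^jW$. The base maps $\Xi_j$ are close to the identity of $W$, and $e^{Q_{j+1}}m=\Xi_{j*}(e^{Q_j}m)$. Let $P^t_j$ be $F_t^j$ followed by the projection of the tube around $F^jW$ onto its base $W$. Put
\[
\Gamma_j(\ell,t)=\int g\circ P_j^t\,dm_\ell=\int g\,e^{Q_j}\,dm .
\]
Then
\begin{equation}\label{eq:incr}
\Gamma_{j+1}-\Gamma_j=\int(g\circ\Xi_j-g)\,e^{Q_j}\,dm .
\end{equation}
By Lemma \ref{lem:growth} and \eqref{eq:g}, the derivatives of \eqref{eq:incr} at the origin are negligible in $j$.

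Define $G_n(s,t;g)=\Gamma_n(\ell_n(s,t),t)$. This function has moderate derivatives on a ball of radius $\const\kappa^{-an}$. For a single field $X$, the limit
\[
\mathsf B(\hz,\bv;X,g)=\lim_{n\to\infty}\partial_t\partial_\bv G_n(0,0;g)
\]
exists, by \ref{U} and \eqref{eq:incr}. It is linear in $X$. The convergence is uniform, so $\mathsf B$ is continuous in $(\hz,\bv)$ if we regard $g$ as the restriction of a fixed function on $M$.

\subsection{Independent perturbations}
\begin{lem}\label{lem:rank}
Let $\bv=(v,\beta)\in\bE(\hz)$ with $v\ne0$, and let $L\geq1$. There are fields $X_1,\dots,X_L$ of the required type and test functions $g_1,\dots,g_L$ such that the matrix $\mathsf B(\hz,\bv;X_i,g_{i'})$ is invertible.
\end{lem}
\begin{proof}
Write $V=V_\bv$. Choose distinct points $w_1,\dots,w_L\in W^\circ$, close to $z_0$, such that:
\begin{itemize}
\item $F^jw_i\ne w_{i'}$ and $w_i\neq z_{-j}$, for all $i,i'$ and all $j\ge1$;
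\item $\operatorname{dist}(w_i,z_{-j})\ge j^{-2}$ for all large $j$.
\end{itemize}
Almost every choice works. Indeed, the fixed points of $F^j$ are isolated in $W$, and the second condition follows from the Borel--Cantelli lemma.

Let $\rho>0$ be small. Let $\chi_i\geq0$ be a bump function of height one, adapted to the ball of radius $\rho$ around $w_i$. Take coordinates $(x,y)$ near $w_i$ in which the volume is standard, $W=\{y=0\}$ and $dy_1(V(w_i))=1$. Set
\[
X_i=\partial_{y_1}\Psi\,\partial_{x_1}-\partial_{x_1}\Psi\,\partial_{y_1},\qquad\Psi=\tfrac12y_1^2\chi_i .
\]
This field is divergence free and vanishes on $W$. On $W$ we have $\nabla_VX_i=\chi_i\,(e_i+\mathcal O(\rho))$, with $e_i=\partial_{x_1}\in E^u$.

In the symplectic case use instead the Hamiltonian $\psi_1\psi_2\chi_i$, where $\psi_1,\psi_2$ vanish on $W$. Choose $d\psi_1(V)=1$ at $w_i$, and $d\psi_2$ symplectically dual at $w_i$ to a unit vector of $E^u$. This is possible because $E^u$ is symplectically orthogonal to $E^u\oplus E^c$. For the same reason $d\psi_2(V)$ is small when $w_i$ is close to $z_0$. So the field again vanishes on $W$, and $\pi^u\nabla_VX_i=\chi_i\,(e_i+o(1))$ for some $e_i\in E^u\setminus\{0\}$.

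In all cases $\|X_i\|_{C^0}\le\Const\rho$ and $\|X_i\|_{C^1}\le\Const$. Let $g_i$ be a fixed profile, rescaled to the same ball and normalised so that
\[
\int\chi_i\,dg_i(e_i)\,dm=1,\qquad\int\bigl(|dg_i|+\rho|d^2g_i|\bigr)\,dm\le\Const .
\]

Let $X=X_i$ and $g=g_{i'}$. The perturbation acts at every time $j$, and $\mathsf B$ is the sum of the contributions of the times $j<0$, $j=0$ and $j>0$. We estimate them as $\rho\to0$.

\smallskip\noindent\emph{The past.}
The image of $W$ at time $-j$ lies within $\Const\lambda^{-j}$ of $z_{-j}$. Hence the backward images of $S=\supp g\cup\{z_0\}$ avoid $\supp X$ for $1\le j\le n_1:=\lfloor\const\rho^{-1/2}\rfloor$. So, for small parameters, the family $\ell_{n_1}$ does not depend on $t$ near $S$.

By \ref{U}, the limits of $\partial_t\ell_n$ and $\partial_t\partial_\bv\ell_n$ at the origin are therefore bounded on $S$ by $\Const e^{-\const n_1}\|X\|_{C^k}$. The norms of $X$ and $g$ are bounded by powers of $\rho^{-1}$, so this contribution tends to zero.

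\smallskip\noindent\emph{The present.}
A perturbation at time zero replaces $g\circ P_n^0$ by $g\circ P_n^0\circ\varphi_t$. Since $X$ vanishes on $W$, the mixed derivative equals $\int dg(dP_n^0\,\nabla_VX)\,dm$. On $W$ we have $dP_n^0\to\pi^u$ as $n\to\infty$. Thus this contribution tends to $1$ if $i=i'$, and it is zero otherwise.

\smallskip\noindent\emph{The future.}
Let $n_2\ge1$ be the first time at which the image of $\supp g$ meets $\supp X$. Then $n_2\to\infty$ as $\rho\to0$. Consider the perturbation at positive times only. The mixed derivative of \eqref{eq:incr} at the origin vanishes for $j<n_2$. For all $j$ it equals
\begin{multline*}
\int\Bigl[dg(\partial_t\partial_\bv\Xi_j)+d^2g(\partial_t\Xi_j,\partial_\bv\Xi_j)\\
+dg(\partial_\bv\Xi_j)\,\partial_tQ_j+dg(\partial_t\Xi_j)\,\partial_\bv Q_j\Bigr]dm .
\end{multline*}

Write the map in tubular coordinates as $(w,y)\mapsto(\mathsf a_t(w,y),\mathsf b_t(w,y))$. Then $\Xi_j=\mathsf a_t(w,V_j)$ and $V_{j+1}\circ\Xi_j=\mathsf b_t(w,V_j)$. Differentiating at the origin gives
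\begin{align*}
\partial_tV_{j+1}&=\partial_y\mathsf b\,\partial_tV_j+\partial_t\mathsf b,\qquad\qquad
\partial_tQ_{j+1}=\partial_tQ_j-\dv_m\partial_t\Xi_j,\\
\partial_t\partial_\bv V_{j+1}&=\partial_y\mathsf b\,\partial_t\partial_\bv V_j+\partial_t\partial_y\mathsf b\,\partial_\bv V_j+\partial_y^2\mathsf b(\partial_tV_j,\partial_\bv V_j)\\
&\quad-d(\partial_\bv V_{j+1})\,\partial_t\Xi_j-d(\partial_tV_{j+1})\,\partial_\bv\Xi_j .
\end{align*}
Here $\|\partial_y\mathsf b\|\le\kappa$, and at most one derivative falls on $X$. Hence, up to moderate factors that do not depend on $\rho$, the vector $\partial_t\Xi_j$ is bounded by $\|X\|_{C^0}$, while $\partial_t\partial_\bv\Xi_j$ and $\partial_tQ_j$ are bounded by $\|X\|_{C^1}$.

By \eqref{eq:g}, the integral is at most
\[
\Const\kappa^{aj}\lambda^{-j}\Bigl(\|X\|_{C^1}\int|dg|\,dm+\|X\|_{C^0}\int|d^2g|\,dm\Bigr)\le\Const\kappa^{aj}\lambda^{-j}.
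\]
The sum over $j\ge n_2$ tends to zero.

\smallskip
So the matrix tends to the identity as $\rho\to0$.
\end{proof}

\subsection{Excluding parameters}
Put $\delta=\kappa^{-a_1n}$. We choose the absolute constant $a_1$ so large that the moderate quantities below are at most $\delta^{-1/10}$. We then choose $N$ so large that the negligible ones are at most $\delta^2$. Both statements are meant for large $n$.

Choose a finite set $\mathcal N_n\subset\hat M$ such that every orbit of $F$ stays within $\delta$ of an element of $\mathcal N_n$ during the times $[-2n,0]$. Such an orbit segment is determined by its first point, so we can arrange $\#\mathcal N_n\le e^{C_1n}$, with $C_1$ depending only on $F$.

\begin{lem}\label{lem:bad}
Let $n$ be large and $|t|\le\delta$. Suppose that $F_t$ has an invisible unit vector $\bv'$ at $\hz'$. Then there are $\hz\in\mathcal N_n$ and $s,\bv\in\bE(\hz)$, with $|s|\le\delta^{9/10}$, such that
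\[
|\partial_\bv G_n(s,t;g)|\le\delta^2
\]
for each $g$ in a given finite set of test functions supported in the interior of $W^\circ(\hz)$. The distance between $(\hz,\bv)$ and $(\hz',\bv')$ tends to zero as $n\to\infty$.
\end{lem}
\begin{proof}
Apply $2n$ graph transforms of $F$ to the $F_t$-plaque at $z'_{-2n}$, and use Lemma \ref{lem:growth} with the roles of $F$ and $F_t$ exchanged. The resulting pairs have size $\delta$ times a moderate factor. Pulling back a point of the last one, we obtain an orbit of $F$ that follows $\hz'$ with this precision during $[-2n,0]$. The same is then true of some $\hz\in\mathcal N_n$.

By continuity, the $F_t$-plaques along $\hz'$ at the times $[-n,0]$ are standard pairs along $\hz$, as close to zero as we wish. The last one, normalised by $Q(z_0)=0$, has a central coordinate $s$ with $|s|\le\delta^{9/10}$.

Write the central family of $F_t$ at $\hz'$ in the coordinates of $\hz$, and parametrise it by its central coordinate. By \ref{U}, it is negligibly close to $\ell_n(\cdot,t)$ in the $C^1$ sense. Consequently there is a vector $\bv$, close to $\bv'$, with the following property. The pair $\ell_n(s,t)$ and its derivative $\partial_\bv\ell_n(s,t)$ differ negligibly from the plaque of $F_t$ at $\hz'$ and its central variation $(V',Q')$ in the direction $\bv'$.

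By Lemma \ref{lem:growth}, applied to the linear family spanned by these data, $\Gamma_n$ and its differential depend on them with a moderate Lipschitz constant. Put $\phi=g\circ P_n^t$, and let $m'$ be the measure on the $F_t$-plaque. Up to a negligible error,
\[
\partial_\bv G_n(s,t;g)=\int\bigl(d\phi(V')+\phi Q'\bigr)\,dm'=\int d\phi(\pi^{cs}V')\,dm' ,
\]
where the last equality is \eqref{eq:invisible} for $F_t$. The map $F_t^n$ expands its centre-stable bundle at most by $\Const\kappa^n$. By \eqref{eq:g}, the last integral is therefore at most $\Const\kappa^n\lambda^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Only density remains to be proved. Let $\mathcal K$ be the compact set of invisible unit vectors of $F$. Fix an integer $L$, to be chosen below.

By Lemma \ref{lem:rank} and the continuity of $\mathsf B$, there are finitely many fields $X_1,\dots,X_J$ and finitely many test functions with the following property. At each point of a neighbourhood of $\mathcal K$, some $L$ of the test functions are supported in the interior of the plaque $W^\circ$ and give an $L\times J$ matrix $\mathsf B$ whose $L$ singular values are at least $\const$. For large $n$ the same is true of $\partial_t\partial_\bv G_n(0,0)$.

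Call $t$ \emph{bad} if $|t|\le\delta$ and $F_t$ is not observable. As $n\to\infty$, the invisible unit vectors of such maps accumulate only on $\mathcal K$. To a bad $t$ we attach the triple $(\hz,s,\bv)$ of Lemma \ref{lem:bad}, with $s$ and $\bv$ rounded to a grid of mesh $\delta^2$. There are at most $e^{C_2n}$ such triples, where $C_2$ depends on $F$ but \emph{not on $L$ or $J$}.

Since $G_n$ has moderate derivatives, Taylor's formula gives, for the $L$ test functions attached to the triple,
\[
\bigl|\partial_\bv G_n(s,0)+\partial_t\partial_\bv G_n(0,0)\,t\bigr|\le\delta^{3/2}.
\]
For a given triple, this confines $t$ to the $\Const\delta^{3/2}$-neighbourhood of an affine subspace of codimension $L$. Hence the proportion of bad parameters in the ball $|t|\le\delta$ is at most
\[
\Const\,e^{C_2n}\delta^{L/2}=\Const\,e^{C_2n}\kappa^{-a_1Ln/2}.
\]
Choose $L>2C_2/(a_1\log\kappa)$. The proportion then tends to zero as $n\to\infty$, so $F_t$ is observable for some arbitrarily small $t$.
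\end{proof}

\section{Lyapunov exponents}
We complete the proof of Theorem \ref{thm:main}. The set $\cA$ is invariant up to null sets, so $\mu(\cA)$ is $0$ or $1$.

\subsection{Claim \ref{i:neg}: negative exponents}
In this case the Pesin stable manifolds are open subsets of the leaves of $\cW$. The claim is then the absolute continuity theorem for stable manifolds; see \cite{QXZ} for endomorphisms.

\subsection{Claim \ref{i:pos}: a positive exponent}
Suppose $\mu(\cA)=1$, and use the discs $\Delta_y$ of Section \ref{sec:ac}. Let $G_y$ be the set of points of the box that are asymptotic to the point of their plaque on $\Delta_y$. By claim \ref{i:asym}, $\int\mu(G_y)\,dy>0$ in a box of positive measure. Fix $y$ with $\mu(G_y)>0$.

Let $\chi^u$ be the sum of the exponents along $E^u$. By the theorems of Birkhoff and Egorov, there is a set $G\subset G_y$ with $\mu(G)>0$ such that, uniformly on $G$:
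\begin{itemize}
\item the orbits approach those of the corresponding points of $\Delta_y$;
\item the Jacobian of $F^n|_{\Delta_y}$ at these points is $e^{n\chi^u+o(n)}$.
\end{itemize}
By bounded distortion, for every $r>0$ these points of $\Delta_y$ can be covered by $e^{n\chi^u+o(n)}$ Bowen balls of length $n$ and radius $r$. The same is then true of $G$.

Katok's formula \cite{Ka} computes the entropy of an ergodic measure from such coverings of sets of any fixed positive measure. It gives $h_\mu(F)\le\chi^u$. On the other hand, for an absolutely continuous invariant measure of a $C^2$ local diffeomorphism, the entropy equals the sum of all positive exponents \cite{Liu}. Hence no central exponent is positive. \qed

\subsection{Claim \ref{i:zero}: compact leaves}
Suppose $\mu(\cA)=1$. Disintegrate $\mu=\int\mu_x\,d\bar\mu(x)$ over the space of leaves, and write $\varrho$ for the density of $\mu_x$ with respect to leaf volume. Let $\bar F$ be the quotient map and $J^c$ the central Jacobian.

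The map $\bar F$ is finite-to-one, so $\mu_{\bar Fx}$ is a finite convex combination in which $F_*\mu_x$ appears with positive weight. For $z$ in the leaf $x$ put
\[
R(z)=\frac{dF_*\mu_x}{d\mu_{\bar Fx}}(Fz)=\frac{\varrho(z)}{\varrho(Fz)J^c(z)} .
\]
Then $\int R^{-1}d\mu\le1$. Hence $\log R$ has integrable negative part, and so does the coboundary $\log\varrho-\log\varrho\circ F$. Such a coboundary has integral zero. By Jensen's inequality, as in Ledrappier's invariance principle \cite{Le},
\[
\int\log J^c\,d\mu=-\int\log R\,d\mu\le0,
\]
with equality only if $F_*\mu_x=\mu_{\bar Fx}$ for almost every $x$. The left hand side is the sum of the central exponents, so it remains to exclude equality.

A leaf contains at most countably many asymptotic classes of positive volume. By claim \ref{i:asym} and Egorov's theorem, almost every leaf $x$ thus contains a set $A$ with $\mu_x(A)>0$ and $\operatorname{diam}F^nA\to0$. In the case of equality, $\mu_{\bar F^nx}(F^nA)=\mu_x(A)$ for all $n$.

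The conditional measures have no atoms. So, by the theorems of Egorov and Poincar\'e, $\bar F^nx$ returns infinitely often to a set of leaves on which $\sup_z\mu_{x'}(B(z,r))\to0$ uniformly as $r\to0$. This is a contradiction. \qed

\section{The central foliation}
\subsection{Conservative diffeomorphisms}
\begin{proof}[Proof of Theorem \ref{thm:cons}]
By Theorem \ref{thm:dense}, the maps $F$ such that both $F$ and $F^{-1}$ are observable form an open and dense set. Let $F$ be such a map, dynamically coherent, with foliations $\cW^{cs}$, $\cW^{cu}$ and $\cW^c$.

We use two classical facts. The stable foliation is absolutely continuous in $M$ \cite{BP}. Under the bunching condition $\kappa^2<\lambda$, it is a $C^1$ foliation inside each centre-stable leaf \cite[Theorem B]{PSW}.

\smallskip
We first show that $\cA(\cW^c)\subset\cA(\cW^{cs})$ up to a null set. In a small box, let $S$ be a Borel set that meets every centre-stable plaque in a set of zero leaf volume. Let $\tilde S$ be the union of the stable plaques that meet $S$ in positive stable volume. By the first fact, $S\subset\tilde S$ up to a null set. By the second fact and Fubini's theorem, $\tilde S$ meets each central plaque in a set of zero central volume. Thus $S\cap\cA(\cW^c)$ is null. Taking for $S$ the singular part of $\cW^{cs}$ proves the inclusion.

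\smallskip
Next, let $J_n^c$ be the Jacobian of $F^n$ along $E^c$. We claim that $J^c_n\to0$ in measure on $\cA(\cW^{cs})$.

By Theorem \ref{thm:main}\ref{i:asym}, in almost every centre-stable plaque this set is covered, up to zero leaf volume, by countably many asymptotic classes. These classes are saturated by stable plaques, along which $J_n^c$ varies by a bounded factor. So it is enough to consider the intersection of one class with one central plaque.

By Egorov's theorem, this intersection is a countable union, up to a set of zero central volume, of sets $A$ whose images have small diameter at all times and diameter tending to zero. Each $F^nA$ then lies in a single central plaque, and
\[
\int_AJ_n^c\,d\vol_c=\vol_c(F^nA)\longrightarrow0 .
\]
The claim follows by integrating over the plaques.

\smallskip
The same arguments apply to $F^{-1}$. Hence, on the invariant set $Z=\cA(\cW^c)$, both $J_n^c$ and $J_{-n}^c$ tend to zero in measure. But $J_{-n}^c\circ F^n=1/J_n^c$ and $F$ preserves volume, so
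\[
\vol(Z\cap\{J_n^c\le1\})=\vol(Z\cap\{J^c_{-n}\ge1\}).
\]
The left hand side tends to $\vol Z$ and the right hand side to zero. Therefore $\vol Z=0$.
\end{proof}

\subsection{Fast-slow systems}
\begin{proof}[Proof of Theorem \ref{thm:fs}]
The central bundle of $F_0$ consists of the vectors $(\xi_e(x,\theta),e)$, $e\in\bR^d$, where $\xi_e$ is the continuous solution of
\begin{equation}\label{eq:xi}
\xi_e\circ f_\theta=Df_\theta\,\xi_e+\partial_ef .
\end{equation}
The map $DF_0$ preserves $e$. So \ref{A1} and \ref{A2} hold for $F_0$, with $\kappa$ arbitrarily close to one, and hence for $F_\ve$. The unstable leaves of $F_0$ are horizontal.

Suppose that $F_0$ has an invisible vector over $\theta$, with slow component $e\neq0$. The linearised graph transform preserves the slow component. Hence that of $V_\bv$ is constant, and $\pi^{cs}V_\bv=(\xi_e,e)$. As $V_\bv$ is $C^1$ and $Q_\bv$ is continuous, invisibility shows that the distribution $\psi=\dv_x\xi_e$ is a continuous function on a plaque.

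Put $\mathsf J=\log|\det\partial_xf|$. Taking the divergence of \eqref{eq:xi} yields
\[
\psi\circ f_\theta-\psi=\partial_e\mathsf J+\partial_x\mathsf J\cdot\xi_e
\]
in the sense of distributions. The right hand side is continuous, and some image of the plaque covers $\bT^q$. So $\psi$ is continuous everywhere and the identity holds pointwise.

At a periodic point, $\xi_e$ is the velocity of the continuation. Summing over a periodic orbit, we find that its multiplier has zero derivative in the direction $e$. Thus $F_0$ has no invisible vector over a detectable $\theta$. Since invisibility is a closed condition, for small $\ve$ the map $F_\ve$ has no invisible vector over a given compact set of detectable $\theta$. This proves case (i).

\smallskip
In case (ii), the Liv\v sic theorem gives, for each $\theta_*$, a periodic orbit of $f_{\theta_*}$ on which $\omega$ has non-zero average, say positive. Take an interval $I\ni\theta_*$ on which the average over its continuation remains positive. Inside $I$ choose a neighbourhood $I_0$ of $\theta_*$ and, to the right of its closure, a non-trivial compact interval $I'$ of detectable points. Finitely many such $I_0$ cover the circle. For small $\ve$ there is no invisible vector over any of the corresponding $I'$.

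Suppose that $F_\ve$ has an invisible vector over some $I_0$. After a bounded number of iterates we obtain an unstable curve that winds around the fast circle, stays within $\Const\ve$ of the initial value of $\theta$, and has an invisible vector at each of its points.

The continuation of the periodic orbit is a normally expanded periodic central leaf of $F_0$. It persists for $F_\ve$, at distance $\mathcal O(\ve)$ \cite{HPS}, and our curve crosses it. Along this leaf, in each period, $\theta$ increases by an amount of order $\ve$ as long as it stays in $I$. So the orbit of the crossing point visits $I'$, carrying an invisible vector with it. This is a contradiction.

\smallskip
Finally, for small $\ve$ the central foliation of $F_\ve$ is a fibration with compact fibres, on which $F_\ve$ is injective \cite[Section 7]{DLPV}. The last assertion thus follows from claims \ref{i:neg} and \ref{i:zero} of Theorem \ref{thm:main}.
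\end{proof}

\subsection{An example}
Consider the family studied in \cite{DLPV},
\[
f(x,\theta)=bx+\sin(2\pi\theta)\bigl[\alpha\sin(2\pi x)+\beta\sin(2\pi bx)\bigr],\qquad\omega=\cos(2\pi x),
\]
with $b\geq2$ an integer and $\alpha,\beta$ such that every $f_\theta$ is expanding. There the sign of the central exponent is governed by $\alpha$.

The fixed point $x=0$ has derivative $b+2\pi(\alpha+b\beta)\sin(2\pi\theta)$. So, if $\alpha+b\beta\ne0$, every $\theta\neq\pm1/4$ is detectable. The function $\omega$ attains its strict maximum at this fixed point, hence it is not cohomologous to a constant.

Theorem \ref{thm:fs} therefore applies. For small $\ve$ and each ergodic absolutely continuous invariant probability, the conditional measures on the central leaves are absolutely continuous if the central exponent is negative, and singular if it is positive or zero.

\end{document}
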